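\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\fp}{\mathfrak p}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\hPhi}{\widehat\Phi}
\newcommand{\tM}{\widetilde M}

\begin{document}

\title{Harmonic Maass Forms with Integer Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the mock modular forms of weight $k\in\frac12\Z$, $k\ne1$, on congruence subgroups that have integer Fourier coefficients. Modulo weakly holomorphic forms, there are only the mock theta functions and the Eisenstein series $E_2$. Any other example would yield $q$-series that are modular forms modulo many primes, and we show that such series must be algebraically dependent.
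\end{abstract}

\maketitle

\section{Introduction}

Let $N$ be a multiple of $4$. Put $\theta(z)=\sum_{n\in\Z}q^{n^2}$ and $j(\gamma,z)=\theta(\gamma z)/\theta(z)$, so that $j(\gamma,z)^2=cz+d$ for $\gamma\in\Gamma_1(N)$. A \emph{harmonic Maass form} of weight $k\in\frac12\Z$ and level $N$ is a smooth function $F$ on the upper half-plane $\HH$ with the following properties.
\begin{enumerate}
\item[(1)] (transformation law) $F(\gamma z)=j(\gamma,z)^{2k}F(z)$ for all $\gamma\in\Gamma_1(N)$.
\item[(2)] (shadow condition) The \emph{shadow}
\[
\xi_kF:=2iy^k\,\overline{\partial F/\partial\bar z}
\]
is a holomorphic modular form of weight $2-k$. In particular $F$ is annihilated by the Laplacian $\xi_{2-k}\xi_k$.
\item[(3)] (growth condition) $F$ has at most linear exponential growth at every cusp.
\end{enumerate}
We write $H_k(N)$ for the space of these functions. Forms on other congruence subgroups, forms with the eta multiplier, and components of forms for a Weil representation are brought into this setting by a substitution $z\mapsto Mz$. For $k\neq 1$ we have $F=F^++F^-$, where
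\begin{equation}\label{eq:fourier}
F^+=\sum_{n\gg-\infty}c(n)q^n,\qquad
F^-=b_0y^{1-k}+\sum_{n\ge1}b_n\Gamma(1-k,4\pi ny)q^{-n}.
\end{equation}
The holomorphic part $F^+$ is called a \emph{mock modular form}. We call $F$ \emph{integral} if $F^+\in\Z((q))$.

Every holomorphic modular form is a shadow (Bruinier and Funke \cite{BF}), and one may ask how well behaved its preimages can be. Lagarias and Rhoades \cite{LR} answered this with respect to growth. In level one, Eisenstein series lift to polyharmonic forms of moderate growth and of every depth, while a nonzero cusp form has no preimage of moderate growth \cite[Proposition 6.6]{LR}. This paper treats the corresponding arithmetic question: which modular forms have an integral preimage?

Generating functions of partitions, of characters and of black hole degeneracies have integer coefficients, so this asks which mock modular forms can occur in a counting problem. Two kinds of examples are known. The first is $E_2^*(z)=E_2(z)-3/(\pi y)$, which lies at the bottom of the weight $2$ tower in \cite{LR} and has constant shadow. The second consists of the \emph{mock theta functions} \cite{Zw,Za,DMZ}, which include Ramanujan's examples and the generating function of Hurwitz class numbers. Their shadows lie in the span $\Theta_w$ of the unary theta series
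\[
\sum_{n\in\Z}\varphi(n)\,n^{w-1/2}q^{tn^2},\qquad w\in\{\tfrac12,\tfrac32\},
\]
where $t$ is a positive integer and $\varphi$ is periodic. We set $\Theta_w=0$ for all other $w$.

\subsection{Integral harmonic Maass forms}
Our main result is that, outside weight one, there are no further examples.

\begin{theorem}\label{thm:main}
Let $k\in\frac12\Z$ with $k\ne1$, and let $I_k$ be the complex span of the integral harmonic Maass forms of weight $k$ and of all levels. Then
\[
\xi_k(I_k)=\begin{cases}
\Theta_{2-k}&\text{if }k=\frac12\text{ or }k=\frac32,\\
\C&\text{if }k=2,\\
0&\text{otherwise.}
\end{cases}
\]
\end{theorem}

Thus a mock modular form of weight $k\ne1$ with integer coefficients is either weakly holomorphic, or a mock theta function, or the sum of a multiple of $E_2$ and a weakly holomorphic form. Nothing is assumed about the level or the principal parts, and the shadow need not be an eigenform. For arbitrary complex coefficients we obtain the following.

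\begin{corollary}\label{cor:discrete}
Let $F\in H_k(N)$ with $k\le\frac12$, and suppose that $\xi_kF\notin\Theta_{2-k}$. Then the coefficients of $F^+$ generate a non-discrete subgroup of $\C$. In particular, either one of them is irrational or their denominators are unbounded.
\end{corollary}

Bruinier, Ono and Rhoades \cite{BOR} showed that CM newforms of weight at least $2$ have, up to scaling, preimages with algebraic coefficients. Ehlen, Li and Schwagenscheidt \cite[Section 1]{ELS} conjecture that algebraic coefficients occur only when the shadow is a unary theta series or a binary theta series of weight at least $2$, and that the denominators are bounded only in the unary case. Theorem \ref{thm:main} proves what this conjecture predicts about integer coefficients in every weight other than one; the constant shadow of $E_2^*$ is the familiar degenerate case.

The existence of integral preimages for all unary theta series is due to Li and Schwagenscheidt \cite{LS}; see also \cite{Zw,DMZ}. Our contribution is the converse. In weight $\frac12$, Bruinier and Ono \cite{BO} showed for suitable newform shadows that a coefficient is algebraic exactly when a central derivative of a twisted $L$-function vanishes. Where it applies, their theorem gives more than ours. In weight $0$, for cuspidal shadows, the converse follows from Andr\'e's algebraicity criterion \cite[Chapter VIII]{An}, and we include a short proof. Both arguments rest on abelian integrals and do not extend to negative weight.

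In negative weight, $p$-adic properties of holomorphic parts were studied by Guerzhoy, Kent and Ono \cite{GKO} and by Bringmann, Guerzhoy and Kane \cite{BGK12,BGK15}. We start from the same Hecke relation as they do. However, this relation does not obstruct $p$-integrality when the Hecke eigenvalue is a $p$-adic unit, and a general eigenform is not known to have any non-ordinary prime. We therefore use many primes at once.

Two cases remain open. Our method says nothing in weight one, where Duke and Li \cite{DL} conjecture that the coefficients are given by logarithms of algebraic numbers. It also does not treat algebraic coefficients in general. It does cover a series over the ring of integers of a number field if all its Galois conjugates are mock modular of weight $k$, since such a series is a linear combination of traces.

\subsection{Roadmap}
Section \ref{sec:two} states the two results from which Theorem \ref{thm:main} is derived. One produces algebraic relations among $q$-series, and the other rules them out. Section \ref{sec:background} collects known facts. Section \ref{sec:eis} shows that an integral form of weight $k\le\frac12$ has cuspidal shadow, and Section \ref{sec:zero} settles weight $0$. Section \ref{sec:modp} shows that the derivative of an unexpected integral mock modular form would be modular modulo a positive proportion of primes. Section \ref{sec:period} discusses period functions. Sections \ref{sec:proofs2} and \ref{sec:proofs1} complete the proofs.

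\subsection{Notation}
We write $z=x+iy$, $e(x)=e^{2\pi ix}$, $q=e(z)$, $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ and $D=q\frac{d}{dq}$. The weight of the shadow is always $w=2-k$. The spaces of cusp forms, holomorphic forms and weakly holomorphic forms of weight $W$ on $\Gamma_1(N)$ are $S_W(N)\subset M_W(N)\subset M^!_W(N)$. The discriminant function is $\Delta=q\prod(1-q^n)^{24}$.

\section{Dependence and independence of $q$-series}\label{sec:two}

The first result concerns arbitrary power series, with no transformation law assumed over $\C$.

\begin{theorem}\label{thm:dep}
Let $K$ be a number field and let $u_1,\dots,u_r\in\OO_K[[q]]$. Suppose that there are constants $B,C\ge1$, a level $N$, and a set $\cP$ of primes of positive lower density with the following properties.
\begin{enumerate}
\item[(1)] {\rm (polynomial growth)} All conjugates of the $n$-th coefficient of each $u_i$ have absolute value at most $(n+2)^C$.
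\item[(2)] {\rm (modularity modulo $p$)} For each $p\in\cP$ there are a prime $\fp\mid p$ of $K$, a series $h_p\in\OO_K[[q]]$ that is nonzero modulo $\fp$, and an integer $W_p\le Cp^B$, such that each $h_pu_i$ is congruent modulo $\fp$ to a form in $M_{W_p}(N)$ with $\fp$-integral coefficients in $K$.
\end{enumerate}
If $r>B+2$, then $P(u_1,\dots,u_r)=0$ for some nonzero homogeneous polynomial $P$ with integer coefficients.
\end{theorem}

This is a modular analogue of the theorem of Perelli and Zannier \cite{PZ} on integer sequences that are recurrent modulo many primes. The proof uses an auxiliary polynomial, in the tradition of the algebraization theorems of the Chudnovskys \cite{CC}, Andr\'e \cite{An}, Bost \cite{Bos}, and Calegari, Dimitrov and Tang \cite{CDT}. Our series need not continue beyond the unit disc. The whole gain comes from Sturm's bound modulo $p$.

\begin{theorem}\label{thm:indep}
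Let $k<0$ or $k=\frac12$. Suppose that the shadows of $F_1,\dots,F_r\in H_k(N)$ are linearly independent cusp forms. Then the $2r$ functions
\[
F_1^+,\dots,F_r^+,\quad DF_1^+,\dots,DF_r^+
\]
are algebraically independent over $\C$.
\end{theorem}

The proof considers a minimal relation, as in the Ostrowski--Kolchin theorem on primitives \cite{Ko}.

\section{Background}\label{sec:background}

\subsection{Growth}
Let $\hgt(z)=\max_{\gamma\in\SL_2(\Z)}\operatorname{Im}(\gamma z)$. Then
\[
\tfrac{\sqrt3}2\le\hgt(z)\le\max(y,1/y),\qquad \hgt(\alpha z)\le\det(\alpha)\hgt(z)
\]
for every integer matrix $\alpha$ of positive determinant. For an integer $m\ge0$, we say that $F\in H_k(N)$ has \emph{pole order at most $m$} if
\[
y^{k/2}|F(z)|\ll\hgt(z)^Ae^{2\pi m\hgt(z)}
\]
for some $A$. Every $F$ has finite pole order, and pole order $0$ means moderate growth at all cusps. Since $y^6|\Delta|\asymp\hgt^6e^{-2\pi\hgt}$, a holomorphic $F$ has pole order at most $m$ exactly when $\Delta^mF\in M_{k+12m}(N)$.

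If $F$ has shadow $g$ and pole order at most $m$, then for each integer $\nu\geq1$ the form $F(\nu z)\in H_k(\nu N)$ has shadow $\nu^{1-k}g(\nu z)$ and pole order at most $\nu m$.

\begin{lemma}\label{lem:growth}
Let $k\le\frac12$, let $F\in H_k(N)$ have pole order at most $m$, and let $M>m$ be an integer. Then $\Delta^MDF^+$ is a power series whose coefficients grow at most polynomially.
\end{lemma}

\begin{proof}
If the shadow is $\sum a(n)q^n$, then $b_n=-(4\pi n)^{k-1}\overline{a(n)}$ for $n\geq 1$ in \eqref{eq:fourier}. These numbers grow polynomially, so $F^-\ll y^{-C}$ for $y\le1$ and some $C$. The functions $\Delta$ and $\Delta^MF$ satisfy bounds of the same shape, and hence so does $\Delta^MF^+$. Integrating along $y=1/n$ bounds its $n$-th coefficient by a power of $n$. Finally,
\[
\Delta^MDF^+=D(\Delta^MF^+)-ME_2\,\Delta^MF^+.\qedhere
\]
\end{proof}

\subsection{Classical results}\label{sec:classical}
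We use the following facts.
\begin{enumerate}
\item[(a)] For an integer $W\ge2$, the space $M_W(N)$ has a basis in $\Z[[q]]$ \cite[Section 12.3]{DI}. Since $\theta$ and $\Delta$ are units in $\Z((q))$, the coefficients of any weakly holomorphic form of weight in $\frac12\Z$ generate a finitely generated subgroup of $\C$.
\item[(b)] (Sturm \cite{St}) Let $W$ be an integer. If a form in $M_W(N)$ has $\fp$-integral coefficients in $K$, and its reduction modulo $\fp$ vanishes at $q=0$ to order greater than $W[\SL_2(\Z):\Gamma_1(N)]/12$, then its reduction is zero.
\item[(c)] (Serre and Stark \cite{SS}) We have $M_{1/2}(N)\subset\Theta_{1/2}$, and these forms are supported on exponents $tn^2$ with $t\mid N$.
\item[(d)] (Siegel's lemma) A system of at most $n/2$ homogeneous linear equations in $n$ unknowns, with integer coefficients bounded by $A\ge1$, has a nonzero integer solution bounded by $nA$.
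\end{enumerate}

\subsection{Hecke operators}
\emph{Hecke operators will be used only for primes $p\equiv1\pmod N$}, so no characters appear. Put $(Q,\epsilon)=(p,0)$ in integral weight and $(Q,\epsilon)=(p^2,1)$ in half-integral weight. Let $U_Q$, $R_p$ and $V_Q$ replace the coefficient $c(n)$ of a $q$-series by $c(Qn)$, $\left(\frac np\right)c(n)$ and $c(n/Q)$ respectively. The Hecke operator in weight $W$ is
\begin{equation}\label{eq:T}
T_p=U_Q+\epsilon p^{W-3/2}R_p+Q^{W-1}V_Q.
\end{equation}
In half-integral weight this is Shimura's $T(p^2)$ \cite{Sh73}. It is a linear combination of slash operators by integer matrices of determinant $Q$. It therefore acts on $H_k(N)$, and it multiplies pole orders by at most $Q$.

On $H_k(N)$ we use the normalization $\cT_p=Q^{w-1}T_p$. Applying it to \eqref{eq:fourier} term by term gives
\begin{equation}\label{eq:cT}
(\cT_pF)^+=\bigl(Q^{w-1}U_Q+\epsilon p^{w-3/2}R_p+V_Q\bigr)F^+,\qquad \xi_k\cT_pF=T_p\,\xi_kF;
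\end{equation}
compare \cite[Section 7]{BO}. In particular $\cT_p$ preserves integrality when $k\le\frac12$.

For $w\ge\frac32$ write
\begin{equation}\label{eq:decomp}
M_w(N)=\cE_w(N)\oplus S^\theta_w(N)\oplus S^0_w(N).
\end{equation}
Here $\cE_w(N)$ consists of the forms orthogonal to all cusp forms. The space $S_w^\theta(N)$ is zero unless $w=\frac32$, in which case it is spanned by the series $\sum\psi(n)nq^{tn^2}$ of level $N$, with $\psi$ an odd Dirichlet character. The space $S^0_w(N)$ is its orthogonal complement in $S_w(N)$.

\begin{proposition}\label{prop:hecke}
Let $w\ge\frac32$. The operators $T_p$ preserve \eqref{eq:decomp} and are simultaneously diagonalizable, with real algebraic integers as eigenvalues. Moreover:
\begin{enumerate}
\item[(1)] $T_p$ acts on $\cE_w(N)$ by $1+Q^{w-1}$.
\item[(2)] Each system of eigenvalues $(\lambda_p)$ on $S_w^0(N)$ is that of a cuspidal eigenform with character modulo $N$. Its weight is $w$ if $w\in\Z$, and $2w-1$ otherwise.
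\item[(3)] The projection onto $\cE_w(N)\oplus S^\theta_w(N)$, and the projection onto each simultaneous eigenspace in $S^0_w(N)$, are polynomials in the $T_p$ with real algebraic coefficients.
\end{enumerate}
\end{proposition}

\begin{proof}
The $T_p$ commute, and they are self-adjoint because $p\equiv1\pmod N$. The theta series spanning $S^\theta_{3/2}(N)$ are eigenforms with $|\lambda_p|=1+p$. Thus the decomposition is preserved.

The operator $T_p$ extends to forms on $\Gamma(N)$. There it is given by the double coset of primitive integer matrices that have determinant $Q$ and are congruent to the identity modulo $N$. This set is stable under conjugation by $\SL_2(\Z)$. Hence $T_p$ commutes with the slash action of $\SL_2(\Z)$, up to a sign character in half-integral weight. By \eqref{eq:T} this character is trivial on $z\mapsto z+1$, whose conjugates generate $\SL_2(\Z)$, so it is trivial. It follows that $T_p$ multiplies the constant term at every cusp by $1+Q^{w-1}$, which proves (1).

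Assertion (2) is clear in integral weight. In half-integral weight it is the Shimura correspondence \cite{Sh73}; see \cite{Ci} for cuspidality when $w=\frac32$. Deligne's bound \cite{De} now gives $|\lambda_p|\le2Q^{(w-1)/2}<1+Q^{w-1}$ on $S^0_w(N)$. So this space shares no system of eigenvalues with the other two summands, and (3) follows by interpolation.
\end{proof}

\subsection{Existence of preimages}

\begin{proposition}\label{prop:duality}
Let $k\le\frac12$. If $F\in H_k(N)$ has shadow in $\cE_w(N)$, then $F-h$ has pole order $0$ for some $h\in M_k^!(N)$.
\end{proposition}

\begin{proof}
By Stokes' theorem \cite[Proposition 3.5]{BF}, the Petersson product of a cusp form with $\xi_kF$ equals its residue pairing with the polar parts of $F$ at the cusps. These pairings therefore vanish. By Serre duality \cite[Theorem 3.1]{Bor}, the polar parts are those of a weakly holomorphic form.
\end{proof}

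\begin{proposition}[Li and Schwagenscheidt {\cite[Corollary 1.5]{LS}}]\label{prop:LS}
Let $k\in\{\frac12,\frac32\}$ and let $\varphi:\Z\to\Z$ be periodic. Then a nonzero constant multiple of $\sum\varphi(n)n^{w-1/2}q^{n^2}$ is the shadow of an integral harmonic Maass form. Consequently $\Theta_w\subset\xi_k(I_k)$.
\end{proposition}

\section{Integral Non-Liftability of Eisenstein Series}\label{sec:eis}

Throughout this section $k\le\frac12$.

\begin{lemma}\label{lem:support}
Let $E\in H_k(N)$ have pole order $0$ and a shadow that is not a cusp form. Then the coefficients $c(n)$ of $E^+$ are nonzero for a set of $n\geq1$ of positive lower density.
\end{lemma}

\begin{proof}
At each cusp the expansion of $E$ is $by^{1-k}+O(1)$, and $b\ne0$ at some cusp. In particular $y^{k/2}|E|\ll\hgt^{w/2}$, so $E\ll1/y$ for $y\le1$. The function $\hgt(z)^w$ is at most the real-analytic Eisenstein series $\sum_{\Gamma_\infty\backslash\SL_2(\Z)}\operatorname{Im}(\gamma z)^w$, whose constant term is $O(y^{1-w})$ for $y\le1$. Hence $\int_0^1|E(x+iy)|^2dx\ll1/y$, and Parseval's identity gives
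\begin{equation}\label{eq:L2}
\sum_{1\le n\le X}|c(n)|^2\ll X.
\end{equation}

Let $\alpha\in\Q$ represent a cusp at which $b\ne0$. The expansion at this cusp shows that for each real $x$,
\[
\lim_{t\to0^+}t\,E(\alpha+t(x+i))=b'(x+i)^{-1}(x-i)^{k-1},
\]
with a constant $b'\ne0$. For $s>0$, closing the contour in the lower half-plane gives
\[
\int_\R(x+i)^{-1}(x-i)^{k-1}e(-sx)\,dx=-2\pi i\,(-2i)^{k-1}e^{-2\pi s}.
\]
Choose a smooth nonzero function $\psi\ge0$ supported in $[1,2]$, and let $\phi(x)=\int\psi(s)e(-sx)\,ds$. Only positive frequencies survive integration against $\phi$, so
\[
t\int_\R E(\alpha+t(x+i))\phi(x)\,dx=t\sum_{n\ge1}c(n)e(n\alpha)e^{-2\pi nt}\psi(nt).
\]
By dominated convergence the left side has a nonzero limit as $t\to0^+$. Therefore $\sum_{1\le n\le X}|c(n)|\gg X$ for large $X$. The lemma follows from \eqref{eq:L2} and the Cauchy--Schwarz inequality.
\end{proof}

\begin{proposition}\label{prop:eis}
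The shadow of an integral form $F\in H_k(N)$ is a cusp form.
\end{proposition}

\begin{proof}
Suppose that the shadow has a nonzero component $g\in\cE_w(N)$. By \eqref{eq:cT} and Proposition \ref{prop:hecke}(3), some element of $I_k$ has shadow in $g+S^\theta_w(N)$. By Proposition \ref{prop:LS}, some $F_1\in I_k$ then has shadow $g$. Replace $N$ by a multiple so that $F_1\in H_k(N)$. The form $g$ remains orthogonal to all cusp forms.

Let $E=F_1-h$ be the form of pole order $0$ given by Proposition \ref{prop:duality}. By Section \ref{sec:classical}(a), the coefficients $c(n)$ of $E^+$ lie in a finitely generated subgroup $\Lambda$ of $\C$. Using Lemma \ref{lem:support}, choose $n\geq1$ with $c(n)\ne0$ whose squarefree part does not divide $N$. Then $\sqrt n\notin\Q(e(1/N))$, so infinitely many primes $p\equiv1\pmod N$ satisfy $\left(\frac np\right)=-1$.

For such $p$, the form $\cT_pE-(1+Q^{w-1})E$ has shadow zero and pole order $0$, so it lies in $M_k(N)$. Its $n$-th coefficient vanishes. This is clear for $k\le0$, and it follows from Section \ref{sec:classical}(c) for $k=\frac12$. By \eqref{eq:cT},
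\[
Q^{w-1}\bigl(c(Qn)-c(n)\bigr)=(1+\epsilon p^{w-3/2})\,c(n).
\]
The left side lies in $p\Lambda$, and the factor on the right is $1$ or $2$ modulo $p$. So $2c(n)\in p\Lambda$ for infinitely many $p$. This forces $c(n)=0$, a contradiction.
\end{proof}

\section{Weight Zero}\label{sec:zero}

The next proof is the argument of Andr\'e's criterion \cite[Chapter VIII]{An}, applied on the universal cover of a modular curve.

\begin{proposition}\label{prop:zero}
An integral form $F\in H_0(N)$ has shadow zero.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:eis} the shadow $g$ is a cusp form of weight $2$. Suppose that $g\ne0$, so that the compact curve $X=X_1(N)$ has positive genus. Put $f=F^+$. Up to a nonzero constant, $F^-$ is the complex conjugate of a primitive of $g$. Hence
\[
\gamma\longmapsto f(\gamma z)-f(z)=F^-(z)-F^-(\gamma z)
\]
is a nonzero homomorphism $\Gamma_1(N)\to\C$ that vanishes on parabolic elements. The differential $df=(\partial F/\partial z)\,dz$ is thus meromorphic on $X$ without residues. So $f$ is a meromorphic function on the universal cover $\widetilde X$, which is a disc or a plane.

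The natural map from the disc $|q|<1$ to $X$ lifts to $\widetilde X$. The lift is unramified at $0$, and it takes only one of the infinitely many values lying above the cusp $\infty$. By the Schwarz lemma, $\widetilde X$ has a coordinate $t=q+O(q^2)$ in which it contains a closed disc $|t|\le R$ with $R>1$.

Let $J$ be the modular invariant, choose $m$ with $q^mf,\ q^mJ\in\Z[[q]]$, and fix $1<R_0<R$. Let $d$ be large and $T=\lfloor d^2/2\rfloor$. The constants $C_i$ below do not depend on $d$. By Cauchy's estimate on $|q|=1/R_0$, the first $T$ coefficients of $q^{2md}f^aJ^b$, for $0\le a,b<d$, are at most $C_1^dR_0^T$. Siegel's lemma gives a nonzero integer polynomial $P$, of degree less than $d$ in each of two variables and with coefficients at most $C_2^dR_0^T$, such that
\[
q^{2md}P(f,J)=O(q^T).
\]

Suppose that this series is nonzero, with leading term $\beta q^n$. Choose a polynomial $h(t)$ with $h(0)=1$ such that $t^mhf$ and $t^mhJ$ are holomorphic on $|t|\le R$. Then $(t^mh)^{2d}P(f,J)$ is holomorphic there and has leading term $\beta t^n$. Hence
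\[
1\le|\beta|\le C_3^d(R_0/R)^T,
\]
which is false for large $d$. So $P(f,J)=0$. For generic $z$ it follows that $f(\gamma z)$ takes only finitely many values as $\gamma$ varies. This is impossible, since a nonzero homomorphism to $\C$ has infinite image.
\end{proof}

\section{Holomorphic Parts Modulo $p$}\label{sec:modp}

Let $\fp$ be a prime of a number field $K$ lying above $p\equiv1\pmod N$. Write $\tM(W,m)$ for the space of reductions modulo $\fp$ of those forms in $M^!_W(N)$ that have $\fp$-integral coefficients in $K$ and pole order at most $m$. Then
\begin{equation}\label{eq:rules}
\begin{aligned}
\tM(W,m)&\subset\tM(W+p-1,m),\\
D\,\tM(W,m)&\subset\tM(W+p+1,m),\\
U_Q\,\tM(W,m)&\subset\tM(W,Qm)\qquad\text{if }W\ge2.
\end{aligned}
\end{equation}
The first inclusion follows from $E_{p-1}\equiv1$. The second follows from $E_{p+1}\equiv E_2$, because $D-\frac W{12}E_2$ raises the weight by $2$ and preserves the pole order. The third holds because $T_p\equiv U_Q$ in \eqref{eq:T}.

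Weight $\frac12$ requires a supply of primes at which the eigenvalue differs from that of a theta series.

\begin{lemma}\label{lem:primes}
Let $(\lambda_p)$ be a system of eigenvalues on $S^0_{3/2}(N)$, contained in a number field $K$. For a set of primes $p\equiv1\pmod N$ of positive lower density, there is a prime $\fp\mid p$ of $K$ with $\lambda_p^2\not\equiv1\pmod\fp$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:hecke}(2), the $\lambda_p$ are eigenvalues of a cuspidal eigenform of weight $2$. All their conjugates are at most $2\sqrt p$ in absolute value. So if $(\lambda_p^2-1)/p$ is an algebraic integer, it belongs to a finite set $\Sigma\subset\OO_K$ that does not depend on $p$.

Let $\rho$ be an $\ell$-adic representation attached to the eigenform. On the absolute Galois group of $\Q(e(1/N))$, consider the continuous function
\[
\psi=\frac{(\operatorname{tr}\rho)^2-1}{\det\rho}.
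\]
For all but finitely many $p\equiv1\pmod N$ we have $\psi(\mathrm{Frob}_p)=(\lambda_p^2-1)/p$. Fix one such prime $p_0$. The ratio $\omega$ of the two Frobenius eigenvalues at $p_0$ has complex absolute value $1$, and
\[
\psi(\mathrm{Frob}_{p_0}^n)=\omega^n+\omega^{-n}+2-p_0^{-n}.
\]
A linear recurrence sequence with finitely many values is eventually periodic. This one is not, since $1/p_0$ is one of its characteristic roots. So the open set on which $\psi\notin\Sigma$ is nonempty.

By the Chebotarev density theorem, $(\lambda_p^2-1)/p$ is not an algebraic integer for a set of $p\equiv1\pmod N$ of positive lower density. If such a prime $p$ is unramified in $K$, then some $\fp\mid p$ does not divide $\lambda_p^2-1$.
\end{proof}

\begin{proposition}\label{prop:modp}
Let $k<0$ or $k=\frac12$. Let $G\in H_k(N)$ have pole order at most $m$, and let its shadow be a nonzero simultaneous eigenvector in $S^0_w(N)$. Suppose that the eigenvalues and the coefficients of $f=G^+$ lie in $\OO_K$. Then for a set of primes $p$ of positive lower density there are a prime $\fp\mid p$ and a weight $W\in k+\Z$, with $W\le p^2$, such that
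\[
Df\bmod\fp\ \in\ \tM(W,mp^4).
\]
\end{proposition}

\begin{proof}
Let $p\equiv1\pmod N$ be large. The form $r_p=\cT_pG-\lambda_pG$ has shadow zero, so it is weakly holomorphic. By \eqref{eq:cT},
\begin{equation}\label{eq:r}
r_p=Q^{w-1}U_Qf+\epsilon p^{w-3/2}R_pf+V_Qf-\lambda_pf.
\end{equation}
In particular its reduction lies in $\tM(k,Qm)$. Note that $DV_Qf\equiv0\pmod p$. We now apply \eqref{eq:rules}.

Suppose that $k<0$, and take any $\fp\mid p$. Then \eqref{eq:r} becomes $r_p\equiv V_Qf-\lambda_pf$. If $\lambda_p\not\equiv0$, we get
\[
Df\equiv-\lambda_p^{-1}Dr_p\in\tM(k+p+1,Qm).
\]
If $\lambda_p\equiv0$, then $f\equiv U_Qr_p\in\tM(k+p-1,Q^2m)$, and so $Df$ reduces into $\tM(k+2p,Q^2m)$.

Suppose that $k=\frac12$, and take $p$ and $\fp$ as in Lemma \ref{lem:primes}. By Euler's criterion $R_p\equiv D^{(p-1)/2}$, so \eqref{eq:r} gives
\[
Dr_p\equiv\bigl(D^{(p-1)/2}-\lambda_p\bigr)Df.
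\]
Since $D^p\equiv D$, it follows that
\[
(1-\lambda_p^2)\,Df\equiv\bigl(D^{(p-1)/2}+\lambda_p\bigr)Dr_p\in\tM\bigl(k+\tfrac12(p+1)^2,\,Qm\bigr).
\]
The factor $1-\lambda_p^2$ is invertible modulo $\fp$.
\end{proof}

\begin{remark}
A unary theta series of weight $\frac32$ has $\lambda_p^2=(1+p)^2$, so the last step fails at every prime. This is how the mock theta functions escape the argument. In weight one we have $\cT_p=U_p+V_p$. The term $U_p$ then survives reduction, and the Hecke relation no longer determines $Df$ modulo $\fp$.
\end{remark}

\section{Period Functions}\label{sec:period}

In this section $k<0$ or $k=\frac12$, and $F\in H_k(N)$ has cuspidal shadow $g=\sum a(n)q^n$. Termwise integration gives the usual formula
\[
F^-(z)=C_k\int_{-i\infty}^{\bar z}\overline{g(\bar\zeta)}\,(z-\zeta)^{-k}\,d\zeta,
\]
with the principal branch and a constant $C_k\ne0$.

Let $\gamma\in\Gamma_1(N)$ have $c\ne0$, and put
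\[
\alpha=-d/c,\qquad t=z-\alpha,\qquad \mu_\gamma=j(\gamma,z)^{2k}.
\]
Then $\mu_\gamma$ is a nonzero constant times $t^k$. The substitution $\zeta\mapsto\gamma\zeta$ shows that $\mu_\gamma^{-1}F^-(\gamma z)$ is given by the same integral with lower limit $\alpha$. Since $F$ is modular, we obtain
\begin{equation}\label{eq:period}
F^+(\gamma z)=\mu_\gamma\bigl(F^+(z)+\Phi_\gamma(z)\bigr),\qquad
\Phi_\gamma(z)=iC_k\int_0^\infty\overline{g(\alpha+is)}\,(t+is)^{-k}\,ds.
\end{equation}
The function $g(\alpha+is)$ decays exponentially at both ends, and $|t+is|\ge|t|$. By Taylor's theorem, as $t\to\infty$ in $\HH$ the function $\Phi_\gamma$ has the asymptotic expansion
\begin{equation}\label{eq:asymp}
\hPhi_\gamma=iC_k\sum_{l\ge0}\binom{-k}{l}i^lm_l\,t^{-k-l},\qquad m_l=\int_0^\infty\overline{g(\alpha+is)}\,s^l\,ds.
\end{equation}
In the same way $\Phi_\gamma'$ has the termwise derivative $\hPhi'_\gamma$ as its expansion. We regard $\mu_\gamma$, $\hPhi_\gamma$ and $\hPhi'_\gamma$ as elements of the field $L=\C((t^{-1/2}))$. They depend linearly on $F$, apart from $\mu_\gamma$, which does not involve $F$.

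\begin{lemma}\label{lem:period}
Suppose that there is a constant $\beta$ such that $\hPhi_\gamma=\beta(1-\mu_\gamma^{-1})$ for every $\gamma\in\Gamma_1(N)$ with $c\ne0$. Then $g=0$.
\end{lemma}

\begin{proof}
Suppose that $k\notin\Z$, and fix $\gamma$. The right side involves only $t^0$ and $t^{-k}$, and no binomial coefficient in \eqref{eq:asymp} vanishes. So $m_l=0$ for all $l\ge1$. For large $l$,
\[
m_l=l!\sum_{n\ge1}\overline{a(n)}\,e(-n\alpha)(2\pi n)^{-l-1}.
\]
If $g\ne0$, the first nonzero term dominates as $l\to\infty$, which is a contradiction.

If $k$ is a negative integer, then $\hPhi_\gamma=\Phi_\gamma$ is a polynomial of degree at most $w-2$, and $\gamma\mapsto\Phi_\gamma$ is the Eichler--Shimura cocycle of $\bar g$. It vanishes on translations. The hypothesis says that it is the coboundary of the constant polynomial $-\beta$. The Eichler--Shimura map is injective \cite[Theorem 8.4]{Sh71}, so $g=0$.
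\end{proof}

\section{Proofs of Theorems \ref{thm:dep} and \ref{thm:indep}}\label{sec:proofs2}

\begin{proof}[Proof of Theorem \ref{thm:dep}]
Let $d$ be a large integer. Implied constants do not depend on $d$. The number of monomials of degree $d$ in $r$ variables is $M=\binom{d+r-1}{r-1}$. Put
\[
T=\left\lfloor\frac{M}{2[K:\Q]}\right\rfloor\asymp d^{r-1}.
\]
By hypothesis (1), all conjugates of the $n$-th coefficient of such a monomial in $u=(u_1,\dots,u_r)$ are at most $(n+2)^{(C+1)d}$ in absolute value.

We seek a homogeneous integer polynomial $P$ of degree $d$ with $P(u)=O(q^T)$. In an integral basis of $K$, this is a system of at most $M/2$ linear equations whose coefficients are integers of size $\exp(O(d\log T))$. Siegel's lemma gives a solution $P\ne0$ whose coefficients also have size $\exp(O(d\log T))$.

Suppose that $P(u)\ne0$, and let $\beta q^n$ be its leading term. Then $n\ge T$, and $\beta$ is a nonzero element of $\OO_K$ with
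\begin{equation}\label{eq:upper}
\log|N_{K/\Q}\,\beta|\ll d\log n.
\end{equation}

Let $p\in\cP$. Since $P$ is homogeneous, $h_p^dP(u)=P(h_pu)$ is congruent modulo $\fp$ to a form in $M_{dW_p}(N)$, and it vanishes to order at least $n$. By Sturm's theorem its reduction is zero whenever $p\le\delta(n/d)^{1/B}$, where $\delta>0$ depends only on $B$, $C$ and $N$. As $h_p$ is nonzero modulo $\fp$, we then have $P(u)\equiv0\pmod\fp$. So every such $p$ divides $N_{K/\Q}\,\beta$.

The ratio $n/d$ tends to infinity with $d$, and $\cP$ has positive lower density. Summing $\log p$ over these primes and using \eqref{eq:upper}, we find
\[
(n/d)^{1/B}\ll d\log n.
\]
Since $d\ll n^{1/(r-1)}$, this gives
\[
n\ll n^{(B+1)/(r-1)}(\log n)^B.
\]
The exponent $(B+1)/(r-1)$ is less than $1$, so $n$ is bounded. For large $d$ this contradicts $n\ge T$. Hence $P(u)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:indep}]
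Put $f=(F_1^+,\dots,F_r^+)$, and let $\Phi_\gamma$ and $\hPhi_\gamma$ now denote the corresponding vectors. Throughout, $\gamma$ ranges over the elements of $\Gamma_1(N)$ with $c\ne0$. Differentiating \eqref{eq:period} with respect to $z$ gives
\[
f'(\gamma z)=\mu_\gamma c^2t^2\Bigl(f'(z)+\Phi_\gamma'(z)+\frac kt\bigl(f(z)+\Phi_\gamma(z)\bigr)\Bigr).
\]
Let $X$ and $Y$ be $r$-tuples of variables. For $P\in\C[X,Y]$, define $P^\gamma\in L[X,Y]$ by the substitution
\[
X\mapsto\mu_\gamma(X+\hPhi_\gamma),\qquad
Y\mapsto\mu_\gamma c^2t^2\,(Y+Z_\gamma),\qquad
Z_\gamma:=\hPhi_\gamma'+\frac kt(X+\hPhi_\gamma).
\]

\emph{Step 1. If $A\in\C[X]$ has degree $n\ge1$, then $A^\gamma-\mu_\gamma^nA$ has degree exactly $n-1$ for some $\gamma$.}

Write $A_n$ and $A_{n-1}$ for the top two homogeneous parts of $A$. The terms of degree $n$ cancel, and the part of degree $n-1$ is $\mu_\gamma^n$ times
\[
\sum_i\hPhi_{\gamma,i}\,\frac{\partial A_n}{\partial X_i}-(1-\mu_\gamma^{-1})A_{n-1}.
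\]
Suppose that this vanishes for all $\gamma$. Take the coefficient of a monomial that occurs in some $\partial A_n/\partial X_i$. We obtain a nonzero linear form $\ell$ and a constant $\beta$, both independent of $\gamma$, such that $\ell(\hPhi_\gamma)=\beta(1-\mu_\gamma^{-1})$. By Lemma \ref{lem:period}, the form $\ell(F_1,\dots,F_r)$ has shadow zero. This contradicts the linear independence of the shadows.

\emph{Step 2. A minimal relation is multiplied by a scalar.}

Let $\mathfrak a\subset\C[X,Y]$ be the ideal of polynomials with $P(f,f')=0$, and suppose that $\mathfrak a\ne0$. Let $P\in\mathfrak a$ and fix $z$. The functions $f$ and $f'$ have period $1$. Therefore the series $P^\gamma(f(z),f'(z))\in L$ is the asymptotic expansion of the zero sequence
\[
P\bigl(f(\gamma(z+n)),f'(\gamma(z+n))\bigr),\qquad t=z+n-\alpha,\quad n\to\infty.
\]
So this series is zero. As $z$ is arbitrary, the coefficient of each power of $t$ in $P^\gamma$ belongs to $\mathfrak a$.

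Order the monomials first by their degree in $Y$, then by their degree in $X$, and break ties in any fixed way. This is a well-ordering. The substitution takes each monomial to a scalar multiple of itself plus smaller monomials. Choose a nonzero $P\in\mathfrak a$ whose leading monomial is least. For a suitable $\sigma_\gamma\in L$, the polynomial $P^\gamma-\sigma_\gamma P$ involves only smaller monomials, and its coefficients with respect to $t$ lie in $\mathfrak a$. By minimality,
\begin{equation}\label{eq:semi}
P^\gamma=\sigma_\gamma P\qquad\text{for all }\gamma.
\end{equation}

\emph{Step 3. The terms of top degree in $Y$.}

Let $s$ be the degree of $P$ in $Y$, and let $A\in\C[X]$ be a nonzero coefficient of a monomial of degree $s$ in $Y$. By \eqref{eq:semi}, $A^\gamma$ is a scalar multiple of $A$, and the scalar must be $\mu_\gamma^{\deg A}$. Step 1 shows that $A$ is constant. So the part of $P$ of degree $s$ in $Y$ is a form $P_s(Y)$ with constant coefficients. Since $P$ is not constant, we have $s\ge1$. Moreover $\sigma_\gamma=(\mu_\gamma c^2t^2)^s$.

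\emph{Step 4. The next terms.}

Choose a monomial in $Y$ that occurs in some $\partial P_s/\partial Y_i$, and let $A\in\C[X]$ be its coefficient in $P$, possibly zero. Comparing the coefficients of this monomial in \eqref{eq:semi} gives
\begin{equation}\label{eq:next}
\ell(Z_\gamma)+(\mu_\gamma c^2t^2)^{-1}A^\gamma=A
\end{equation}
for all $\gamma$, with a fixed nonzero linear form $\ell$.

Suppose that $\deg A\le1$, and let $A_1$ be the linear part of $A$. The linear part of \eqref{eq:next} is
\[
kt^{-1}\ell(X)+(ct)^{-2}A_1(X)=A_1(X).
\]
The coefficient of $t^{-1}$ gives $k\ell=0$, which is false.

Suppose instead that $n=\deg A\ge2$. The terms of degree $n$ in \eqref{eq:next} give $\mu_\gamma^{n-1}=c^2t^2$, so $k(n-1)=2$. This forces $k=\frac12$ and $n=5$. But then $A^\gamma-\mu_\gamma^5A=-\mu_\gamma^5\,\ell(Z_\gamma)$ has degree at most $1$ for every $\gamma$, contrary to Step 1. Hence $\mathfrak a=0$.
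\end{proof}

\section{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:discrete}}\label{sec:proofs1}

\begin{proof}[Proof of Theorem \ref{thm:main}]
All the listed shadows occur, by Proposition \ref{prop:LS} and the example of $E_2^*$. For $k\ge\frac32$ there are no others, because $M_{1/2}(N)\subset\Theta_{1/2}$, $M_0(N)=\C$, and $M_w(N)=0$ for $w<0$. The case $k=0$ is Proposition \ref{prop:zero}.

Now let $k<0$ or $k=\frac12$, and let $F\in H_k(N)$ be integral. By Proposition \ref{prop:eis} its shadow is a cusp form. It remains to show that the component of the shadow in $S^0_w(N)$ is zero. Suppose that it is not.

By Proposition \ref{prop:hecke}(3) and \eqref{eq:cT}, a polynomial in the $\cT_p$ with real algebraic coefficients takes $F$ to a form $G$ whose shadow $g$ is a nonzero simultaneous eigenvector in $S^0_w(N)$. After multiplying by a positive integer, we may write
\[
G=\sum_i\beta_iG_i,\qquad\beta_i\in\OO_K.
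\]
Here the finitely many forms $G_i\in H_k(N)$ are integral, and $K$ is a number field containing the eigenvalues of $g$. Let $m$ bound the pole orders of the $G_i$. Put $f=G^+$ and
\[
u_\nu(z)=\Delta(z)^{7m+1}\,(Df)(\nu z),\qquad\nu=1,\dots,7.
\]

We verify the hypotheses of Theorem \ref{thm:dep}. Every Galois conjugate of $u_\nu$ is a linear combination of the series $\Delta(z)^{7m+1}(DG_i^+)(\nu z)$. The forms $G_i(\nu z)$ have pole order at most $7m$. So Lemma \ref{lem:growth} shows that $u_\nu\in\OO_K[[q]]$ and that hypothesis (1) holds.

For the primes $\fp\mid p$ of Proposition \ref{prop:modp}, the series $Df$ is congruent to a weakly holomorphic form $\rho_p$ of weight at most $p^2$ and pole order at most $mp^4$. Put $h_p=\theta^\epsilon\Delta^{7mp^4}$. Then
\[
h_pu_\nu\equiv\theta(z)^\epsilon\,\Delta(z)^{7mp^4+7m+1}\rho_p(\nu z)\pmod\fp.
\]
The seven forms on the right are holomorphic modular forms of level $420N$. They have a common integral weight, which is $O(p^4)$. So hypothesis (2) holds with $B=4$.

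Since $7>B+2$, the $u_\nu$ satisfy a nontrivial homogeneous relation. Dividing by a power of $\Delta$, we find that the seven functions $(Df)(\nu z)$ are algebraically dependent. Up to nonzero constants, they are the derivatives of the holomorphic parts of the forms $G(\nu z)$. The shadows $\nu^{1-k}g(\nu z)$ of these forms are cusp forms with distinct orders of vanishing at $\infty$, so they are linearly independent. This contradicts Theorem \ref{thm:indep}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:discrete}]
A discrete subgroup of $\C$ is contained in a lattice $\Z\omega_1+\Z\omega_2$. If the coefficients lie in this lattice, then $F^+=\omega_1f_1+\omega_2f_2$ with $f_1,f_2\in\Z((q))$. The function $\overline{F(-\bar z)}$ also belongs to $H_k(N)$, and its holomorphic part is $\bar\omega_1f_1+\bar\omega_2f_2$. Since $\omega_1\bar\omega_2\ne\bar\omega_1\omega_2$, solving these two equations expresses $F$ as a linear combination of two integral forms. Theorem \ref{thm:main} then gives $\xi_kF\in\Theta_{2-k}$, contrary to the hypothesis.
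\end{proof}

\end{document}
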